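\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Gu}{G^T_{\mathrm u}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mir}{\operatorname{mir}}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}

\title{Integral Structure for Newton Non-Degenerate Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

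\begin{abstract}
We compute the periods of all vanishing cycles of an isolated hypersurface singularity whose Milnor number is the generic one for its set of monomials. The answer identifies the Milnor lattice with the $\Gamma$-integral structure on a relative $K$-group of the Berglund--H\"ubsch transpose, formed from a rectangular exponent matrix. This extends a theorem of Milanov and Zha from the ADE singularities to all weighted homogeneous and all Newton non-degenerate isolated singularities. The condition on the Milnor number is necessary. We also prove a version for non-isolated singularities with an arbitrary group of diagonal symmetries.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\CC[x_1,\dots,x_n]$ have an isolated critical point at the origin. Integration over vanishing cycles embeds the Milnor lattice of $f$ in a vector space that is defined by algebra alone. The position of the lattice in this space is transcendental information. It is needed, for example, to write the monodromy data of the Frobenius structure of $f$ in a monomial basis. Milanov and Zha \cite[Theorem~1.3]{MZ} determined it for the simple singularities in three variables. They showed, case by case, that the lattice is the image of a relative equivariant $K$-group of the Berglund--H\"ubsch dual under a Chern character corrected by the $\Gamma$-class. They expected the same for all \emph{invertible} polynomials, that is, for weighted homogeneous isolated singularities with as many monomials as variables.

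Invertible polynomials are very special. They have no continuous parameters and their monodromy has finite order. Some weights, such as those of $x_1^{16}+x_1x_2^5+x_1x_3^3+x_2^2x_3^2$, carry no invertible polynomial at all. Our purpose is to show that neither invertibility nor homogeneity is needed, and to give one formula for the mirror map that covers all cases.

\subsection{Singularities with prescribed monomials}

Let $A=(a_{ij})$ be an $m\times n$ matrix of rank $n$ whose rows $a_1,\dots,a_m$ are distinct non-zero vectors in $\ZZ^n_{\geq0}$. Put
\[
f=f_c=\sum_{i=1}^m c_ix^{a_i},\qquad c\in\CC^m .
\]
Let $\mu(A)$ be the minimum over $c$ of the Milnor number $\mu(f_c)$ at the origin. It is attained on a Zariski open set. The equality $\mu(f)=\mu(A)<\infty$ holds in the following two cases.
\begin{enumerate}
\item $f$ is a Newton non-degenerate isolated singularity with exponent matrix $A$ \cite{Ko}. If the rank is less than $n$, we first add high powers of the variables to $f$.
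\item $f$ is any weighted homogeneous isolated singularity, and $A$ lists the monomials of degree~$1$. We choose coordinates whose weights are at most $1/2$ \cite{Sa}. Then for each $j$ there is a monomial $x_j^b$ or $x_j^bx_{j'}$ of degree $1$ with $b\geq2$, so $A$ has rank $n$.
\end{enumerate}

Let $B$ be a Milnor ball and let $V_\lambda=B\cap f^{-1}(\lambda)$, where $\lambda>0$ is small. The Milnor lattice is $H_n(B,V_\lambda;\ZZ)\cong\widetilde H_{n-1}(V_\lambda;\ZZ)$. We want to compute the periods
\[
\int_{\gamma_\lambda}\omega_k,\qquad \omega_k=x^k\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},\qquad k\in\ZZ^n_{>0},
\]
of all its elements $\gamma$. Their $\lambda$-derivatives are the integrals of $\omega_k/df$ over $\partial\gamma_\lambda$.

In the weighted homogeneous case, fix a basis of monomials $x^{k-\mathbf 1}$ of the Milnor ring $H_f$, where $\mathbf 1=(1,\dots,1)$. Using the residue pairing, define an isomorphism $\Psi\colon H_n(B,V_\lambda;\CC)\to H_f$ by
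\begin{equation}\label{psi}
\int_{\gamma_\lambda}\omega_k=\frac{\lambda^{\deg x^k}}{\Gamma(1+\deg x^k)}\,\big(\Psi(\gamma),x^{k-\mathbf 1}\big).
\end{equation}
This is the map $\Psi$ of \cite{MZ}. We omit a factor $1/2\pi$, both here and in $\ch_\Gamma$ below.

\subsection{K-theoretic interpretation of the Milnor lattice}

The $\Gamma$-integral structure was introduced by Iritani \cite{Ir}, who matched it with the lattice of thimbles of the mirror for weak Fano toric orbifolds. Chiodo--Iritani--Ruan \cite{CIR} brought it to Landau--Ginzburg models and treated Fermat polynomials. The closest result after \cite{MZ} that we know of is due to Otani--Takahashi \cite{OT}. They proved the analogous statement for invertible polynomials of chain type, using graded matrix factorizations. For hypersurfaces in an algebraic torus, Han \cite{Han} compared periods with the K-theory of toric Calabi--Yau orbifolds. The extension of the transposition of \cite{BH} to rectangular matrices is an instance of Clarke's duality \cite{Cl}.

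We need a triangulation. Let $\Lambda$ be a large constant depending only on $A$. Call $c\in\RR^m_{>0}$ \emph{tropical} if
\[
\Big|\sum\alpha_i\log c_i\Big|>\Lambda\sum|\alpha_i|
\]
for each non-zero solution of $\sum\alpha_ia_i=0$, $\sum\alpha_i=0$ with minimal support. Tropical vectors form a non-empty open set. For tropical $c$, let $\Sigma$ be the set of those $\sigma\subset\{1,\dots,m\}$ for which there are points $x\in(\CC^*)^n$ arbitrarily close to $0$ with
\[
|c_ix^{a_i}|=\max_{i'}|c_{i'}x^{a_{i'}}|\qquad\text{for all }i\in\sigma .
\]
This is the regular triangulation of the Newton diagram determined by $c$. We write $J(\sigma)$ for the set of $j$ such that $a_{ij}>0$ for some $i\in\sigma$.

The transposed polynomial and its symmetry group are
\[
f^T(y)=\sum_{j=1}^nw_j(y),\quad w_j(y)=\prod_{i=1}^my_i^{a_{ij}},\qquad
G^T=\{h\in(\CC^*)^m\mid w_j(h)=1\ \forall j\}.
\]
For $y\in\CC^m$ put $\sigma_y=\{i\mid y_i=0\}$, and let $U=\{y\mid\sigma_y\in\Sigma\}$. Then $X=[U/G^T]$ is a toric orbifold of dimension $n$. It contains
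\[
V^T=\{f^T=1\},\qquad Z=\{w_j\in\RR_{\geq0}\ \forall j\},\qquad X_\sigma=\{y_i=0\ \forall i\in\sigma\}.
\]
For an invertible polynomial $U=\CC^n$, and $(X,V^T)$ is the pair considered in \cite{MZ}.

Write $G^T=\Gu\times G^T_+$, with $\Gu$ compact and $G^T_+\subset\RR^m_{>0}$. We identify a subset of $X$ with its preimage in $U/G^T_+$. Its K-theory is the $\Gu$-equivariant topological K-theory of this preimage. A subscript $c$ denotes compact supports. Let $L_i$ be the line bundle of the character $h\mapsto h_i$, and let $D_i=c_1(L_i)$.

Orbifold cohomology $H^*_{\rm orb}$ is the sum over $h\in G^T$ of the cohomology of the fixed loci modulo $G^T$. We write $\beta_h$ for the components of a class $\beta$. Let $\ch_h(E)$ be the sum of the Chern characters of the eigenbundles of $h$, each multiplied by its eigenvalue. For $h=e^{2\pi\ii\ell}$ with $\ell\in\QQ^m$, let $\bar\ell_i\in(0,1]$ be congruent to $\ell_i$ modulo $\ZZ$. The map $\ch_\Gamma$ of \cite{Ir,MZ} is given by
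\begin{equation}\label{chG}
\ch_\Gamma(E)_{h^{-1}}=\prod_{i=1}^m\Gamma(\bar\ell_i+D_i)\cup(2\pi\ii)^{\deg/2}\ch_h(E),
\end{equation}
where $\deg$ is the real cohomological degree. It is an isomorphism over $\CC$ \cite{AR}.

If $J(\sigma)=\{1,\dots,n\}$, then $X_\sigma$ is a closed subset of $Z$, so compactly supported classes on $Z$ can be integrated over the orbifold $X_\sigma$. When $\mu(A)<\infty$, Proposition~\ref{rel} below identifies the cohomology of $(X,V^T)$ with the compactly supported cohomology of $Z$, over $\QQ$. Thus $\int_{X_\sigma}$ is also defined on relative classes.

For a vector $\xi$ write $\xi_+=\sum\xi_i$. Put
\[
\sigma_\ell=\{i\mid\ell_i\notin\ZZ_{\leq0}\},\qquad \LL_k=\{\ell\in\QQ^m\mid \ell A=k,\ \sigma_\ell\in\Sigma\},
\]
and
\[
Q_\ell(D)=\prod_{i=1}^m\frac{\Gamma(\ell_i+D_i)}{\Gamma(\bar\ell_i+D_i)}\prod_{i\notin\sigma_\ell}D_i .
\]
The function $Q_\ell$ is rational, has rational coefficients, and is regular at $D=0$. If $\ell\in\LL_k$, then $J(\sigma_\ell)=\{1,\dots,n\}$, because all $k_j>0$. We may therefore define
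\begin{equation}\label{I}
I_k(\beta)=\sum_{\ell\in\LL_k}\int_{X_{\sigma_\ell}}\frac{\lambda^{\ell_++D_+}\,c^{-\ell-D}}{\Gamma(1+\ell_++D_+)}\,Q_\ell(D)\,\beta_{e^{-2\pi\ii\ell}} .
\end{equation}
This is a variant of the $\Gamma$-series of \cite{GKZ,BoH}.

\begin{Theorem}\label{t1}
Suppose that $\mu(A)<\infty$, and let $\Sigma$ be the triangulation of any tropical vector. Then $K^1(X,V^T)=0$ and $K^0(X,V^T)\cong\ZZ^{\mu(A)}$. For every $c\in\CC^m$ with $\mu(f_c)=\mu(A)$ there is an isomorphism of Abelian groups
\[
\Phi\colon\ H_n(B,V_\lambda;\ZZ)\longrightarrow K^0(X,V^T)
\]
such that
\[
\int_{\gamma_\lambda}\omega_k=I_k\big(\ch_\Gamma\Phi(\gamma)\big)
\]
for all $\gamma$, all $k\in\ZZ^n_{>0}$ and all small $\lambda>0$. The series converges if $c$ is tropical with triangulation $\Sigma$. For the other values of $c$ it is continued analytically along a path in $\{\mu(f_c)=\mu(A)\}$, on which $\Phi$ depends. The classical monodromy corresponds to the tensor product with $L_1\cdots L_m$.
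\end{Theorem}

The hypothesis $\mu(f_c)=\mu(A)$ cannot be weakened, since otherwise the two lattices have different ranks. In the homogeneous case the theorem takes the form given in \cite{MZ}, with an explicit mirror map.

\begin{Corollary}\label{c1}
Suppose that all $x^{a_i}$ have degree $1$ for some positive weights, and that $f=f_c$ has an isolated singularity. The formula
\begin{equation}\label{mir}
\big(\mir^{-1}(\beta),x^{k-\mathbf 1}\big)=\sum_{\ell\in\LL_k}\int_{X_{\sigma_\ell}}c^{-\ell-D}Q_\ell(D)\,\beta_{e^{-2\pi\ii\ell}},
\end{equation}
imposed on the basis monomials and continued in $c$ as above, defines an isomorphism $\mir\colon H_f\to H^*_{\rm orb}(X,V^T;\CC)$. The map
\[
\mir^{-1}\circ\ch_\Gamma\colon\ K^0(X,V^T)\longrightarrow\Psi\big(H_n(B,V_\lambda;\ZZ)\big)
\]
is an isomorphism of Abelian groups. If $f$ is invertible and all $c_i=1$, then $\mir$ is defined over $\QQ$ and sends $x^{k-\mathbf 1}$ to the twisted sector of $e^{2\pi\ii kA^{-1}}$.
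\end{Corollary}

\subsection{Non-isolated singularities and orbifolds}\label{s:orb}

Theorem~\ref{t1} will follow from a statement in which $\mu(A)$ may be infinite. Let $G\subset(\CC^*)^n$ be any group that fixes all $x^{a_i}$, and let $M=\{\theta\in\RR^n\mid e^{2\pi\ii\theta}\in G\}$. From now on the group $G^T$ above is denoted by $G^T_{\max}$, and
\[
G^T=\{h\in(\CC^*)^m\mid h^{A\theta}=1\ \forall\theta\in M\}\subset G^T_{\max}.
\]
We define $X$, $V^T$, $Z$ and $\ch_\Gamma$ with this group. A class $\gamma$ in the equivariant K-homology $K^G_*(B,V_\lambda)$ has Chern characters $\ch_g(\gamma)\in H_*(B^g,V^g_\lambda;\CC)^G$, $g\in G$. They are characterized by
\[
\langle\ch_gE,\ch_g\gamma\rangle=\operatorname{tr}\big(g\mid\langle E,\gamma\rangle\big),\qquad E\in K_G^*(B,V_\lambda).
\]

Let $g=e^{2\pi\ii\theta}\in G$ with $\theta\in[0,1)^n$, and let $\CC^J$ be its fixed subspace. Call $i$ \emph{active} if $J(\{i\})\subset J$. Write $\ph(z)=z/|z|$. On the open set $Z^J=Z\cap\{w_j>0\ \forall j\notin J\}$ the function $\chi_g=\ph(y^{A\theta})$ is locally constant, and it is an eigenfunction of $G^T_{\max}/G^T$. Given a compactly supported class $\beta$ on $Z$, take its component that transforms like $\chi_g^{-1}$. By Lemma~\ref{iso}, this component is the extension by zero of a unique class $\beta^g$ on $Z^J$ that transforms in the same way. If $J(\sigma)=J$, put
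\[
\int_{\sigma,g}\beta=(2\pi\ii)^{(|J|-n)/2}\int_{X_\sigma\cap Z^J}\chi_g\,\beta^g .
\]
The domain is the product of a complex orbifold and $\RR_{>0}^{n-|J|}$. The orientation of the second factor is fixed in Section~\ref{s:gamma}.

Let $x^k$ be a $G$-invariant monomial that involves exactly the variables $x_j$, $j\in J$. Put $\omega_k=x^k\bigwedge_{j\in J}dx_j/x_j$. In the definition of $\LL_k$ we now also require $\ell_i=0$ for inactive $i$. Define $I^g_k$ by \eqref{I}, with $\int_{\sigma_\ell,g}$ in place of $\int_{X_{\sigma_\ell}}$. For $g=1$ nothing has changed.

\begin{Theorem}\label{t2}
Let $A$ and $G$ be arbitrary and let $c$ be tropical. There are isomorphisms
\[
\Phi\colon\ K^G_p(B,V_\lambda)\longrightarrow K^{n-p}_c(Z),\qquad p\in\ZZ/2,
\]
such that for all $\gamma$, $g$ and $k$ as above, and all small $\lambda>0$,
\[
\int_{\ch_g(\gamma)_\lambda}\omega_k=I^g_k\big(\ch_\Gamma\Phi(\gamma)\big).
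\]
The series converges absolutely. If $\mu(A)<\infty$, then $K^*_c(Z)\cong K^*(X,V^T)$.
\end{Theorem}

For a non-isolated singularity the isomorphism concerns all of the K-homology, but we evaluate only the periods of forms of top degree.

The proof uses several known ideas. Our model of the Milnor fiber is a local relative of the skeleta in \cite{RSTZ,Ga}. The map $\Phi$ is a T-duality defined by a Poincar\'e bundle; see \cite{Tr} for T-duality in the K-theory of mirror pairs. The comparison of periods with volumes of faces of a moment polyhedron is in the spirit of \cite{AGIS}.

An equivariant map will be called an \emph{equivalence} if it is a weak homotopy equivalence on the fixed set of every closed subgroup. We use freely that semialgebraic pairs with a compact group action have equivariant cell structures \cite{PS}.

\section{Period map image of the Milnor lattice}

In this section $c$ is tropical. The letter $C$ denotes constants that depend only on $A$. The number $\Lambda$ will have to exceed finitely many such constants.

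\subsection{Dominant monomials}

Put $z_i=c_ix^{a_i}$ and $\|z\|=\max|z_i|$. At a point where $z\neq0$, call $i$ \emph{dominant} if $|z_i|\geq e^{-\Lambda}\|z\|$. We use neighborhoods of the origin of the form
\[
N=\{x\in\CC^n\mid \|z\|<\epsilon^{b_0},\ |x_j|<\epsilon^{b_j}\ \forall j\}\subset B .
\]

\begin{Lemma}\label{flow}
There are positive integers $b_0,\dots,b_n$ such that the following holds for small $\epsilon$. At each point of $N^*=N\cap\{z\neq0\}$ the vectors $a_i$ with $i$ dominant are linearly independent. Let $\nu_1,\dots,\nu_m$ be locally Lipschitz functions on $N^*$ with $\re\nu_i\leq0$ and $|\nu_i|\leq r$. Then there is a flow $\dot x_j=\xi_j(x)x_j$ on $N^*$, defined for all positive times, such that
\[
\dot z_i=\nu_iz_i\quad\text{for dominant }i,\qquad |\dot z_i|\leq Cr|z_i|\quad\text{for all }i .
\]
If the $\nu_i$ are real, so are the $\xi_j$.
\end{Lemma}

\begin{proof}
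Up to scale there are finitely many minimal linear relations $\sum\alpha_ia_i=\sum\beta_je_j$ among the $a_i$ and the standard basis vectors. Choose $b=(b_1,\dots,b_n)$ with $\langle\beta,b\rangle\neq0$ whenever $\beta\neq0$. Then choose $b_0>|\langle\beta,b\rangle/\alpha_+|$ whenever $\alpha_+\neq0$.

Suppose that at $x\in N^*$ such a relation involves only dominant indices $i$ and indices $j$ with $|x_j|\geq\epsilon^{b_j}/2$. Taking logarithms of absolute values in $\prod(z_i/c_i)^{\alpha_i}=x^\beta$ gives
\[
\alpha_+\log\|z\|=\langle\beta,b\rangle\log\epsilon+O(1),
\]
uniformly in $x$ and $\epsilon$. For small $\epsilon$ this forces first $\alpha_+=0$ and then $\beta=0$. But then $\sum\alpha_i\log c_i=\sum\alpha_i\log(|z_i|/\|z\|)$, which is impossible for tropical $c$. So these $a_i$ and $e_j$ are independent.

Consider the system $\langle a_i,\xi\rangle=\nu_i$ for dominant $i$, and $\xi_j=0$ for $|x_j|\geq\epsilon^{b_j}/2$. Near a given point both index sets can only shrink. Hence there is a local solution obtained by applying to $\nu$ one of finitely many real matrices that depend only on $A$. A partition of unity gives a global solution. Along its flow $\|z\|$ does not increase, and $x_j$ does not move when $|x_j|\geq\epsilon^{b_j}/2$. Since $\xi$ is bounded, $z$ cannot vanish in finite time. Thus trajectories stay in $N^*$.
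\end{proof}

Put $R=\log(2m)$. Let $R'>R$ be a constant depending only on $A$, to be chosen in Section~\ref{s:sum}. For $0<\lambda_0<\epsilon^{b_0}$ put
\[
t_i=\lambda_0/c_i,\qquad r_i(v)=\langle a_i,v\rangle+\log t_i,\qquad O=\{v\in\RR^n\mid e^{-v_j}<\epsilon^{b_j}\ \forall j\}.
\]
Thus $z_i(e^{-v})=\lambda_0e^{-r_i(v)}$.

\begin{Lemma}\label{faces}
If first $\epsilon$ and then $\lambda_0$ are chosen small enough, the following holds.
\begin{enumerate}
\item[(a)] If $x\in N\cap(\CC^*)^n$, then $\{i\mid |z_i|>e^{-R}\|z\|\}\in\Sigma$.
\item[(b)] If $\sigma\in\Sigma$ and $\tau\in[0,R]^\sigma$, there is $v\in O$ with $r_i(v)=\tau_i$ for $i\in\sigma$ and $r_i(v)\geq R'$ for $i\notin\sigma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a constant $\nu\in[-R',0]^m$, and let $x'$ be the image of $x$ under the time-one flow of Lemma~\ref{flow}. If $i$ stays dominant, then $|z_i(x')|=e^{\nu_i}|z_i(x)|$. Otherwise both $|z_i(x)|$ and $|z_i(x')|$ are at most $e^{CR'-\Lambda}\|z(x)\|\leq e^{-R'}\|z(x)\|$.

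For (a), take $\nu_i=\min\big(0,\log(e^{-R}\|z(x)\|/|z_i(x)|)\big)$. At $x'$ all monomials in the given set have maximal modulus. For small $\epsilon$ this can happen in $N\cap(\CC^*)^n$ only for a set in $\Sigma$.

For (b), consider the points $x=e^{-v}\in N$ with $z_i=\|z\|$ for all $i\in\sigma$. They form a convex set in the coordinates $v$, on which $\inf\|z\|=0$. So for small $\lambda_0$ one of them has $\|z\|=\lambda_0$. Apply the flow with $\nu_i=-\tau_i$ for $i\in\sigma$ and $\nu_i=-R'$ otherwise.
\end{proof}

By (b), $\Sigma$ is a simplicial subfan of the normal fan of $\{r_i\geq0\ \forall i\}$. By (a), $\Sigma$ is a locally constant function of the tropical vector $c$.

\subsection{A model of the Milnor fiber}

Let $\DD$ be the closed unit disc. Put $\sigma_v=\{i\mid r_i(v)<R\}$ and
\begin{gather*}
Y_\sigma=\{\zeta\in\DD^n\mid\zeta^{a_i}=1\ \forall i\in\sigma\},\\
\Y=\{(v,\zeta)\in O\times\DD^n\mid r_i(v)\geq0\ \forall i,\ \ \zeta\in Y_{\sigma_v}\}.
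\end{gather*}
Let $\partial\Y\subset\Y$ be the set where some $r_i$ vanishes. The group $G$ acts on $\zeta$. By Lemma~\ref{faces}(a), $\sigma_v\in\Sigma$ on $\Y$. We map $\Y$ to $N$ by $x_j=e^{-v_j}\zeta_j$. On $\partial\Y$ one of the $z_i$ equals $\lambda_0=\|z\|$, and each of the others is positive or has modulus at most $\lambda_0/2m$. Hence $\partial\Y$ maps to $B^+=B\cap\{\re f>0\}$.

\begin{Proposition}\label{model}
The maps $(\Y,\partial\Y)\to(B,B^+)\leftarrow(B,V_\lambda)$ are equivalences.
\end{Proposition}

\begin{proof}
The fixed sets in $\CC^n$ are coordinate subspaces, and every step below applies to each of them.

\emph{Step 1.} The second map is an equivalence by Milnor's fibration theorem \cite[Section~5]{Mi}. The sets $N$ and the round balls are sublevel sets of proper continuous semialgebraic functions that vanish only at $0$. By Hardt's triviality theorem \cite[Theorem~9.3.2]{BCR}, inclusions between small members of either family are equivalences after intersecting with $\{\re f>0\}$. The two families are interleaved, so $N^+=N\cap B^+\subset B^+$ is an equivalence.

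\emph{Step 2.} Put $N_i=N\cap\{\re z_i>\|z\|/2m\}$ and $N'=\bigcup N_i$. We compare $N^+$ with $N'$. Use Lemma~\ref{flow} with $\nu_i=\bar z_i/\|z\|-1$. Along a trajectory with time $\tau$ put
\[
\tilde z=e^\tau z,\qquad F=\re\sum\tilde z_i,\qquad E=\max\re\tilde z_i .
\]
For dominant $i$ the derivative of $\tilde z_i$ is $|\tilde z_i|^2/\|\tilde z\|$. For the other $i$ its modulus is at most $Ce^{-\Lambda}\|\tilde z\|$. In terms of right derivatives we get
\[
\dot F\geq\tfrac12\|\tilde z\|,\qquad \tfrac{d}{d\tau}\|\tilde z\|\leq E,\qquad\text{and on $N'$:}\quad \dot E\geq E^2/\|\tilde z\| .
\]
So $F$ increases, and on $N'$ neither $E$ nor $E/\|\tilde z\|$ decreases. Thus both open sets $N^+$ and $N'$ are forward invariant.

A trajectory in $N'$ has $\|\tilde z\|\geq E(0)>0$, so it enters $N^+$. Suppose that a trajectory in $N^+$ never enters $N'$. Then $F\leq mE\leq\|\tilde z\|/2\leq\dot F$. So $F$ grows at least like $e^\tau$, while $\|\tilde z\|$ grows at most like $e^{\tau/2m}$, a contradiction. Hence every compact subset of $N^+$ or $N'$ flows into $N^+\cap N'$. The inclusions of $N^+\cap N'$ in $N^+$ and in $N'$ are therefore equivalences.

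\emph{Step 3.} It remains to show that $\Y$ is equivariantly contractible and that $\partial\Y\to N'$ is an equivalence. Put $\partial_\sigma\Y=\Y\cap\{r_i=0\ \forall i\in\sigma\}$ and $N_\sigma=\bigcap_{i\in\sigma}N_i$. By the gluing lemma it suffices to compare these two sets for each non-empty $\sigma$. If $\sigma\notin\Sigma$, both are empty by Lemma~\ref{faces}(a).

Let $\sigma\in\Sigma$, and let $v_\sigma$ be given by Lemma~\ref{faces}(b) with $\tau=0$. Moving $v$ along a segment to $v_\sigma$ does not enlarge $\sigma_v$. This retracts $\partial_\sigma\Y$ onto $\{v_\sigma\}\times Y_\sigma$. For $\sigma=\varnothing$ it retracts $\Y$ onto $\DD^n$. Next, $Y_\sigma$ retracts onto
\[
Y^0_\sigma=\{\zeta\in(S^1)^{J(\sigma)}\mid\zeta^{a_i}=1\ \forall i\in\sigma\}.
\]
In $N_\sigma$, shrink the coordinates $x_j$, $j\notin J(\sigma)$, to $0$. Then rotate the arguments of the $z_i$, $i\in\sigma$, to $0$, using the independence of the $a_i$. What remains is the product of $Y^0_\sigma$ with a set that is convex in logarithmic coordinates. So $\partial_\sigma\Y\to N_\sigma$ is an equivalence.
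\end{proof}

\subsection{Integrals of monomial forms}\label{s:mon}

Fix $\gamma\in K^G_*(B,V_\lambda)=K^G_*(\Y,\partial\Y)$, and fix $g$ and $J$ as in Section~\ref{s:orb}. Represent the degree $|J|$ part of $\ch_g(\gamma)$ by a semialgebraic relative cycle $\delta$ in $(\Y^g,\partial\Y^g)$. On $\Y^g$ we have $\zeta_j=0$ for $j\notin J$, so $\sigma_v$ consists of active indices. Put $\Sigma_J=\{\sigma\in\Sigma\mid J(\sigma)=J\}$.

Let $s$ vary in the box $\mathcal S=\prod_i(\log t_i-R,\log t_i)$. Put
\[
P(s)=\{v\in\RR^n\mid s_i+\langle a_i,v\rangle\geq0\ \forall i\}.
\]
Let $P_\sigma(s)$ be the open face on which equality holds exactly for $i\in\sigma$. Let $\delta_\sigma(s)$ be the part of $\delta$ over $P_\sigma(s)$. Near it we have $x^{a_i}=e^{-\langle a_i,v\rangle}$ for $i\in\sigma$. For almost all $s$ it is therefore a chain, oriented as a fiber of the real map $(\log x^{a_i})_{i\in\sigma}$. It carries the Gelfand--Leray form
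\[
\omega_{k,\sigma}=\omega_k\Big/\bigwedge_{i\in\sigma}d\log x^{a_i}.
\]

\begin{Lemma}\label{key}
For each of the finitely many pairs $\sigma\in\Sigma_J$, $h\in G^T$ with $h_i=1$ for $i\notin\sigma$, there is a linear functional $\langle\ \rangle_{\sigma,h}$ on $\CC[[D_1,\dots,D_m]]$ with the following properties.
\begin{enumerate}
\item[(a)] It depends only on the terms of degree at most $n$. For $i\notin\sigma$ we have $\langle D_iF\rangle_{\sigma,h}=\langle F\rangle_{\sigma\cup\{i\},h}$, where the right side means $0$ if $\sigma\cup\{i\}\notin\Sigma_J$.
\item[(b)] Suppose that $k$ is as in Section~\ref{s:orb} and $k=\ell A$, where $\ell$ has support $\sigma$. Then for almost all $s\in\mathcal S$
\[
\int_{\delta_\sigma(s)}\omega_{k,\sigma}=\big\langle e^{s\cdot(\ell+D)}\big\rangle_{\sigma,e^{2\pi\ii\ell}} .
\]
\end{enumerate}
\end{Lemma}

We construct these functionals from $\Phi(\gamma)$ in Section~\ref{s:gamma}. That construction does not use the rest of the present section.

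Let $F(\xi_1,\dots,\xi_m)$ be holomorphic apart from simple poles along the hyperplanes $\xi_i\in\ZZ_{\leq0}$. For $\ell\in\LL_k$ put
\[
[F]_\ell=\Big\langle F(\ell+D)\prod_{i\notin\sigma_\ell}D_i\Big\rangle_{\sigma_\ell,e^{2\pi\ii\ell}} .
\]

\begin{Lemma}\label{mon}
For every $p\in\ZZ^m_{\geq0}$,
\[
t^{-p}\int_\delta x^{pA}\,\omega_k=\sum_{\ell\in\LL_k}\Big[t^\xi\prod_{i=1}^m\frac1{\xi_i+p_i}\Big]_\ell ,
\]
and only finitely many terms are non-zero.
\end{Lemma}

\begin{proof}
Let $\mathcal I(s)$ be the integral of $\omega_k$ over the part of $\delta$ above $P(s)$. Put $\partial_\sigma=\prod_{i\in\sigma}\partial/\partial s_i$. As distributions on $\mathcal S$, we have $\partial_\sigma\mathcal I=0$ unless $\sigma$ is a simplex of active indices. In the latter case Fubini's theorem gives $\partial_\sigma\mathcal I=\int_{\delta_\sigma(s)}\omega_{k,\sigma}$.

For $j\in J$, the contraction of $\omega_k$ with $x_j\partial/\partial x_j$ has differential $k_j\omega_k$. It restricts to $a_{ij}\omega_{k,\{i\}}$ on $\delta_{\{i\}}(s)$. Stokes' theorem gives
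\[
\sum_ia_{ij}\,\frac{\partial\mathcal I}{\partial s_i}=k_j\,\mathcal I .
\]
For $j\notin J$ both sides of this equation vanish.

Thus $\mathcal I$ solves a system with constant coefficients. The common zeros of the symbols are the vectors $\ell$ with $\ell A=k$ whose support is a simplex of active indices. There are finitely many, they are rational, and their supports lie in $\Sigma_J$. It follows that $\mathcal I=\sum_\ell e^{s\cdot\ell}\varphi_\ell(s)$ with polynomials $\varphi_\ell$.

Fix such an $\ell$, with support $\sigma$. By Lemma~\ref{key}(b), $\partial_\sigma(e^{s\cdot\ell}\varphi_\ell)=\langle e^{s\cdot(\ell+D)}\rangle_{\sigma,e^{2\pi\ii\ell}}$. The operator $\partial_\sigma$ is invertible on $e^{s\cdot\ell}\CC[s]$, so this determines $\varphi_\ell$. Let $s\to\log t$, and note that $\omega_k$ vanishes on $\partial\Y$. We obtain
\[
\int_\delta\omega_k=\sum_{\substack{\ell A=k\\ \sigma=\operatorname{supp}\ell\in\Sigma_J}}\Big\langle t^{\ell+D}\prod_{i\in\sigma}\frac1{\ell_i+D_i}\Big\rangle_{\sigma,e^{2\pi\ii\ell}} .
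\]
If $p$ is supported on active indices, apply this to $k+pA$ and call the summation variable $\ell+p$. We always have $\sigma_\ell\subset\operatorname{supp}(\ell+p)$. Lemma~\ref{key}(a) now identifies the two sums term by term, and shows that the terms with $\operatorname{supp}(\ell+p)\notin\Sigma_J$ vanish. If $p_i>0$ for an inactive $i$, both sides are $0$.
\end{proof}

\subsection{The $\Gamma$-series}\label{s:sum}

\begin{Proposition}\label{series}
For small $\lambda>0$,
\[
\int_{\ch_g(\gamma)_\lambda}\omega_k=\sum_{\ell\in\LL_k}\Big[\frac{\lambda^{\xi_+}c^{-\xi}}{\Gamma(1+\xi_+)}\prod_{i=1}^m\Gamma(\xi_i)\Big]_\ell .
\]
The series converges absolutely, and does so locally uniformly for complex coefficient vectors near~$c$.
\end{Proposition}

\begin{proof}
If $J=\varnothing$, then $\LL_k=\{0\}$, all $D_i$ act as zero, and the claim is Lemma~\ref{mon} with $p=0$. Let $J\neq\varnothing$. Denote the left side by $\Pi(\lambda)$ and the right side by $S(\lambda)$. We will show that the Laplace transforms of $\Pi'$ and $S'$ differ by an exponentially small amount.

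\emph{Step 1: convergence.} Let $\ell\in\LL_k$. At the points $x\to0$ in the definition of $\sigma_\ell\in\Sigma$ we have $|x^k|\geq c^{-\ell}\|z\|^{\ell_+}$, since $\ell_i\leq0$ for $i\notin\sigma_\ell$. Therefore $\ell_+>0$. The vectors $\ell$ have a common denominator $d$ that depends only on $A$. Put $\varrho=1/(2md)$, and let $\mathbb T_\ell$ be the torus $|\xi_i-\ell_i|=\varrho$. On it each $\xi_i$ is at distance at least $\varrho$ from $\ZZ$, and $\re\xi_+\geq1/2d$.

Evaluating $x^k$ at the point of Lemma~\ref{faces}(b) with $\tau=0$ gives $t^\ell\leq\exp(-R'\sum_{i\notin\sigma_\ell}|\ell_i|)$. The entries of $\ell$ in $\sigma_\ell$ are linear functions of $k$ and of the other entries. With $|\ell|=\sum|\ell_i|$, Cauchy's estimate yields
\begin{equation}\label{cauchy}
\big|[t^\xi F]_\ell\big|\leq\mathrm{const}\cdot e^{-R'|\ell|/C}\max_{\mathbb T_\ell}|F|,
\end{equation}
where the constant is independent of $\ell$ and $F$.

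Put $b(\xi)=\prod\Gamma(\xi_i)/\Gamma(\xi_+)$ and $\eta=\re\xi$. On $\mathbb T_\ell$, Stirling's formula and the reflection formula give
\[
\log|b(\xi)|=\sum\eta_i\log|\eta_i|-\eta_+\log\eta_++O(1+|\ell|).
\]
The main term is continuous and homogeneous of degree $1$ in $\eta$, so $|b|\leq C^{1+|\ell|}$. We choose $R'$ so large that, in \eqref{cauchy}, this bound and the bound \eqref{delta} below give series that converge geometrically. Since
\[
S(\lambda)=\sum_\ell\big[t^\xi\, b(\xi)\,(\lambda/\lambda_0)^{\xi_+}/\xi_+\big]_\ell ,
\]
the convergence statements follow for $\lambda\leq\lambda_0$. Moreover $S(0)=0$ and $S'$ is integrable.

\emph{Step 2: the exponential integral.} For $T>0$ consider the meromorphic function
\[
e_T(u)=\int_0^1e^{-T\tau}\tau^{u-1}d\tau=\sum_{p\geq0}\frac{(-T)^p}{p!\,(u+p)} .
\]
We have $f/\lambda_0=\sum x^{a_i}/t_i$. Expand the exponential and use Lemma~\ref{mon}. The double series converges absolutely by \eqref{cauchy}, and we get
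\begin{equation}\label{diff}
\int_\delta e^{-Tf/\lambda_0}\omega_k-\int_0^{\lambda_0}e^{-T\lambda/\lambda_0}S'(\lambda)\,d\lambda=\sum_\ell[t^\xi\Delta_T]_\ell ,
\end{equation}
where $\Delta_T=\prod e_T(\xi_i)-b(\xi)e_T(\xi_+)$. We claim that on $\mathbb T_\ell$
\begin{equation}\label{delta}
|\Delta_T|\leq C^{1+|\ell|}e^{-T/2}.
\end{equation}
Split the integral defining $e_T$ at $1/2m$, and expand the exponential in the first part. This gives $|e_T(\xi_i)|\leq C(2m)^{|\xi_i|}e^{T/2m}$. Also $|e_T(\xi_+)|\leq2d$. Hence $|\Delta_T|\leq C^{1+|\ell|}e^{T/2}$, which implies \eqref{delta} when $T\leq|\ell|+2$.

If $T>|\ell|+2$, let $u$ be one of $\xi_1,\dots,\xi_m,\xi_+$. Then $|u|\leq T-1$, so
\[
|T^{-u}\Gamma(u)-e_T(u)|\leq\int_1^\infty e^{-T\tau}\tau^{|u|}d\tau\leq e^{-T}.
\]
Replacing every $e_T(u)$ by $T^{-u}\Gamma(u)$ turns $\Delta_T$ into $0$. The total error is at most $e^{-T}C^{1+|\ell|}e^{T/2}$. This proves \eqref{delta}, so \eqref{diff} is $O(e^{-T/2})$.

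\emph{Step 3: inversion.} If $f$ vanishes on $\CC^J$, then $H_{|J|}(B^g,V^g_\lambda)=0$ and we put $\delta'=0$. Otherwise trivialize the fibers $V_\lambda^g$ semialgebraically over some interval $(0,\lambda_1]$. The boundary of our class sweeps out a bounded semialgebraic chain. We close it up in the contractible fiber $V^g_0$, on which $\omega_k$ vanishes, and call the result $\delta'$. In both cases $\Pi(\lambda)$ is the integral of $\omega_k$ over $\delta'\cap\{f\leq\lambda\}$. So $\Pi(0)=0$, the derivative $\Pi'$ is integrable, and
\[
\int_{\delta'}e^{-Tf/\lambda_0}\omega_k=\int_0^{\lambda_1}e^{-T\lambda/\lambda_0}\Pi'(\lambda)\,d\lambda .
\]
The chains $\delta$ and $\delta'$ differ by a boundary and a compact chain in $\{\re f>0\}$. Together with Step~2, this shows that for some $\lambda_2>0$ the function
\[
T\longmapsto\int_0^{\lambda_2}e^{T(\lambda_2-\lambda)}\big(\Pi'(\lambda)-S'(\lambda)\big)d\lambda
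\]
is bounded for $T>0$. It is entire of exponential type, it is bounded for $\re T\leq0$, and it tends to $0$ as $T\to-\infty$. By the Phragm\'en--Lindel\"of and Liouville theorems it vanishes. Hence $\Pi=S$ on $(0,\lambda_2)$.
\end{proof}

\section{K-theoretic interpretation}

We now construct $\Phi$ and prove the two theorems. Until Section~\ref{s:end}, $c$ is tropical.

\subsection{The Poincar\'e bundle}

Let $s\in\mathcal S$. By Lemma~\ref{faces}(b), $P_\sigma(s)\neq\varnothing$ for all $\sigma\in\Sigma$. By the Kempf--Ness theorem, each $G^T_+$-orbit in $U$ therefore contains exactly one point such that
\begin{equation}\label{moment}
\pi|y_i|^2=s_i+\langle a_i,u\rangle,\qquad 1\leq i\leq m,
\end{equation}
for some $u\in\RR^n$. This defines the moment map $u\colon X\to P(s)$, which depends continuously on $s$. By Lemma~\ref{faces}(a), it is proper over $O$. Write $y_i=|y_i|e^{2\pi\ii\phi_i}$. The reduced K\"ahler form $\sum d\langle a_i,u\rangle\wedge d\phi_i$ represents $s\cdot D$.

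Let $\mathcal N\subset\Y\times Z$ be the open set where $\sigma_y\subset\sigma_v$. A \emph{frame} at $(v,\zeta,y)\in\mathcal N$ is a pair $(\theta,p)\in\RR^n\times\ZZ^m$ such that
\[
\zeta_j=e^{2\pi\ii\theta_j}\quad\text{for }j\in J(\sigma_y),\qquad p_i=\langle a_i,\theta\rangle\quad\text{for }i\in\sigma_y .
\]
Frames exist, and they extend continuously to nearby points with $p$ constant. Given two frames, choose $\nu\in\ZZ^n$ with $\nu_j=\theta'_j-\theta_j$ for $j\in J(\sigma_y)$. The vector $p'-p-A\nu$ vanishes on $\sigma_y$, so we may impose the relation
\[
(\theta,p,\xi)\sim\big(\theta',p',\ph(y^{p'-p-A\nu})\,\xi\big),\qquad\xi\in\CC .
\]
It does not depend on the entries $\nu_j$ with $j\notin J(\sigma_y)$, because $w_j(y)>0$ for such $j$. This is the reason for restricting to $Z$. The same $\nu$ can be used at nearby points, so the transition functions are continuous. They clearly form a cocycle.

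We obtain a line bundle $\PP$ on $\mathcal N$. It is $G\times\Gu$-equivariant: the element $(e^{2\pi\ii\theta_0},h)$ acts by
\begin{equation}\label{action}
(\theta,p,\xi)\longmapsto(\theta+\theta_0,\ p+A\theta_0,\ h^p\xi).
\end{equation}

The closed set $\{u(y)=v\}\subset\Y\times Z$ lies in $\mathcal N$, misses $\partial\Y\times Z$, and is proper over $\Y$. Pull back the Thom class of $\RR^n$ by $u(y)-v$ and multiply it by $\PP$. This gives a class $\kappa$ in $K^n_{G\times\Gu}$ supported on this closed set. For $\gamma\in K^G_p(\Y,\partial\Y)$, the slant product $\kappa/\gamma$ lies in $R(G)\otimes K^{n-p}_c(Z)$. We define $\Phi(\gamma)$ to be the coefficient of the trivial representation. By homotopy invariance it does not depend on $s$.

\subsection{The isomorphism of lattices}

For a subcomplex $\Sigma'\subset\Sigma$, let $\Y[\Sigma']$ be the closed subset of $\Y$ where $\sigma_v\in\Sigma'$. Let $Z[\Sigma']$ be the open subset of $Z$ where $\sigma_y\in\Sigma'$. We write $\partial$ for the intersection with $\partial\Y$. Since $\sigma_y\subset\sigma_v$ on the support of $\kappa$, we get maps
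\[
\Phi\colon\ K^G_p(\Y[\Sigma'],\partial)\longrightarrow K^{n-p}_c(Z[\Sigma']).
\]
They commute with inclusions of subcomplexes and, up to sign, with the long exact sequences of such inclusions.

\begin{Proposition}\label{tdual}
These maps are isomorphisms for every $\Sigma'$.
\end{Proposition}

\begin{proof}
We add one simplex $\sigma$ at a time, starting with $\sigma=\varnothing$. By the five lemma it suffices to treat the relative terms. In this proof $J=J(\sigma)$, and $J^c$, $\sigma^c$ are the complements.

By excision, the relative term on the left is the K-homology of $(Q,\partial Q)\times Y_\sigma$. Here $Q\subset O$ is defined by $0\leq r_i\leq R$ for $i\in\sigma$ and $r_i\geq R$ otherwise. On $\partial Q$, some $r_i$ with $i\in\sigma$ equals $0$ or $R$. The affine map $(r_i)\colon Q\to[0,R]^\sigma$ is onto by Lemma~\ref{faces}(b). Multilinear interpolation between preimages of the vertices gives a section, and $Q$ retracts onto it along segments. So the relative term is that of
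\begin{equation}\label{piece}
\big([0,R]^\sigma,\partial[0,R]^\sigma\big)\times Y_\sigma .
\end{equation}

On the right the new stratum is $P_\sigma(s)\times F_\sigma$, where
\[
F_\sigma=\{y\in(S^1)^{\sigma^c}\mid w_j(y)=1\ \forall j\notin J\}.
\]
The section meets the open cell $P_\sigma(s)$ transversally in one point. Hence the Thom class restricts to a Bott generator on $(0,R)^\sigma\times P_\sigma(s)$. The bundle $\PP$ is pulled back from $Y_\sigma\times F_\sigma$. It remains to show that $\PP$ induces an isomorphism $K^G_*(Y^0_\sigma)\to K^*_{\Gu}(F_\sigma)$.

Let $A_\sigma$ be the matrix with rows $a_i$, $i\in\sigma$. Let $M_\sigma$ be the kernel of $A_\sigma\colon M/\ZZ^{J^c}\to\ZZ^\sigma$, and let $p$ run over representatives of its cokernel. The groupoid $[Y^0_\sigma/G]$ is equivalent to the disjoint union of the groupoids $[\Theta_p/M_\sigma]$, where $\Theta_p=\{\theta\in\RR^J\mid A_\sigma\theta=p\}$. On the other hand, the sequence
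\[
0\to M_\sigma\xrightarrow{\ A\ }\ZZ^{\sigma^c}/A\ZZ^{J^c}\to\ZZ^m/AM\to\ZZ^\sigma/A_\sigma M\to0
\]
is exact, and its middle terms are the character groups of $F_\sigma$ and $\Gu$. Therefore
\begin{equation}\label{dual}
F_\sigma/\Gu=\widehat M_\sigma:=\operatorname{Hom}(M_\sigma,S^1),
\end{equation}
and the characters of the common stabilizer are given by the bundles $L^p=\prod L_i^{p_i}$. So $K^*_{\Gu}(F_\sigma)=\bigoplus_pL^p\otimes K^*(\widehat M_\sigma)$.

Over $\Theta_p\times F_\sigma$ the frame $(\theta,p)$, extended by zeros, identifies $\PP$ with $L^p$. By \eqref{action}, an element $\theta_0\in M_\sigma$ acts by the factor $y^{-A\theta_0}$. Thus our map is the direct sum over $p$ of the transforms
\[
K^{M_\sigma}_*(\Theta_p)\to K^*(\widehat M_\sigma)
\]
defined by the standard Poincar\'e bundle. Splitting $M_\sigma$ into cyclic groups splits this transform into a tensor product. A finite factor gives the map that sends a representation to its multiplicity function, which is bijective. A factor $\ZZ$ gives the slant product with $1\otimes1\pm e\otimes e\in K^0(S^1\times S^1)$, where $e$ generates $K^1(S^1)$. This is bijective too.
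\end{proof}

\subsection{The $\Gamma$-integral structure}\label{s:gamma}

Let $g$ and $J$ be as in Section~\ref{s:orb}. We first justify the definition of $\int_{\sigma,g}$.

\begin{Lemma}\label{iso}
Extension by zero $H^*_{{\rm orb},c}(Z^J)\to H^*_{{\rm orb},c}(Z)$ is an isomorphism on the parts that transform like $\chi_g^{-1}$.
\end{Lemma}

\begin{proof}
We have $G^T_{\max}/G^T=\operatorname{Hom}(G,S^1)$, and $\chi_g$ transforms by the character $g$. By \eqref{dual}, each sector of $Z\setminus Z^J$ is a union of strata $P_\sigma(s)\times\widehat M_\sigma$ with $J(\sigma)\not\subset J$. The group acts on $\widehat M_\sigma$ by translations, through the dual of $M_\sigma\to G$. So the characters that occur in the cohomology of the stratum are images of torsion elements of $M_\sigma$. These images fix $\CC^{J(\sigma)}$, and $g^{-1}$ does not.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
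Put
\begin{equation}\label{functional}
\langle F\rangle_{\sigma,h}=\int_{\sigma,g}F(D)\,(2\pi\ii)^{\deg/2}\ch_h\Phi(\gamma).
\end{equation}
Property (a) holds because the section $y_i$ of $L_i$ vanishes transversally on $S=X_\sigma\cap Z^J$, and has no zeros there if $i$ is inactive.

For (b), let $h=e^{2\pi\ii\ell}$. By the K\"unneth formula, over $\CC$ the class $\kappa$ is a sum of exterior products. The multiplicity of the trivial representation is the average of the traces. Hence
\[
\ch_h\Phi(\gamma)=\frac1{|G|}\sum_{g'\in G}\ch_{(g',h)}(\kappa)\big/\ch_{g'}(\gamma).
\]
Over $\Y^g$ the support of $\kappa$ lies in $Z^J$, and by \eqref{action} the element $g$ acts on $\PP$ by $\chi_g^{-1}$. Apart from this factor, $\ch_{(g,h)}(\kappa)$ is invariant under $G^T_{\max}/G^T$. The same applies to every $g'$, so only the term $g'=g$ contributes to \eqref{functional}. The factor $\chi_g^{-1}$ cancels against the weight $\chi_g$. The factor $1/|G|$ is absorbed by replacing $G^T$ with $G^T_{\max}$ in the definition of the orbifold $S$, which we now do.

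Compute $\Phi$ with the moment map of the given $s$. For almost all $s$, a cycle representing $\ch_g(\gamma)$ is transverse to the faces of $P(s)$. Pairing with the Thom class then amounts to passing to the fiber product of this cycle and $S$ over $\RR^n$. There $h$ acts on $\PP$ by $h^p=\zeta^k$. Also $e^{s\cdot\ell}=e^{-\langle k,v\rangle}$, so $e^{s\cdot\ell}\zeta^k=x^k$. The contribution of $\delta$ to the right side of (b) is therefore
\begin{equation}\label{fp}
\int_{\delta\times_{\RR^n}S}x^k\exp\big(s\cdot D+2\pi\ii\,c_1(\PP)\big).
\end{equation}
The other homogeneous parts of $\ch_g(\gamma)$ contribute the same integral over their own fiber products, times powers of $2\pi\ii$.

Over $S$ we have $J(\sigma_y)=J$, and we use frames with $\theta_j=0$ for $j\notin J$. The formula
\[
\nabla=d-2\pi\ii\sum_i\big(p_i-\langle a_i,\theta\rangle\big)d\phi_i
\]
is compatible with changes of frame and descends to the quotient. It is regular, because the coefficient of $d\phi_i$ vanishes identically near $y_i=0$. So $c_1(\PP)$ is represented by $-\sum d\langle a_i,\theta\rangle\wedge d\phi_i$. On the fiber product $u=v$. Hence, over the open face $P_\sigma(s)$, the exponent in \eqref{fp} is the form
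\[
\sum_{i\notin\sigma}d\langle a_i,v-2\pi\ii\theta\rangle\wedge d\phi_i=-\sum_{j\in J}d\log x_j\wedge d\psi_j,\qquad\psi_j=\sum_{i\notin\sigma}a_{ij}\phi_i .
\]
We used that $d\psi_j=0$ for $j\notin J$, since $w_j>0$.

The fiber of $S$ over a point of $P_\sigma(s)$ is the quotient orbifold of the torus $(\RR/\ZZ)^J$, with coordinates $\psi$, by the circles $a_i$, $i\in\sigma$. Put $r=|J|-|\sigma|$. Choose a basis $e'_1,\dots,e'_{|J|}$ of $\ZZ^J$ whose last $|\sigma|$ vectors span the saturation of $\sum_{i\in\sigma}\ZZ a_i$. Let $\iota$ be the index of this lattice in its saturation, and write $\psi=\sum\psi'_be'_b$. The functions $x^{a_i}$, $i\in\sigma$, are constant on the fiber product. So our form equals $-\sum_{b\leq r}d\log x^{e'_b}\wedge d\psi'_b$. The fiber is a torus with coordinates $\psi'_1,\dots,\psi'_r$ and stabilizer of order $\iota$. Integration along it turns the integrand of \eqref{fp} into
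\[
\pm\,\iota^{-1}x^k\bigwedge_{b\leq r}d\log x^{e'_b}=\pm\,\omega_{k,\sigma}.
\]
This form has degree $r$, so the other homogeneous parts of $\ch_g(\gamma)$ contribute nothing. We have proved (b) up to a sign.

The sign is a matter of linear algebra, so it can be found on a local test chain. Let $\zeta$ be constant, and let $v$ range over an open subset of a translate of $\RR^J$, oriented by $\bigwedge_{j\in J}d\log x_j$. Then $x^{-k}\omega_{k,\sigma}$ is positive on the slice, and our $2$-form is the symplectic form of the fiber product. So the sign is $+$ exactly when the fiber product has its symplectic orientation. Whether it does is independent of $\sigma$. Indeed, the complex factor of $S$ has even dimension, and on each face the Jacobian of $u$ with respect to the action of the positive real torus is positive definite. For $g=1$ we make the sign $+$ by the choice of sign of the Thom class. For $g\neq1$ we do so by the choice of orientation of $\RR^{n-|J|}_{>0}$.
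\end{proof}

Substitute \eqref{functional} in Proposition~\ref{series} and compare with \eqref{chG} and \eqref{I}. This gives the period formula of Theorem~\ref{t2}. The map $\Phi$ is an isomorphism by Propositions~\ref{model} and~\ref{tdual}. Only the last sentence of that theorem remains to be proved.

\subsection{The relative K-group of an isolated singularity}

Since $A$ has rank $n$, there is an action of the additive group $\CC^n$ on $U$ by diagonal matrices, such that $\theta$ multiplies $w_j$ by $e^{\theta_j}$. We call it \emph{rescaling}. Put $X^+=\bigcup_j\{\re w_j>0\}$ and $Z^-=\{w_j\in\RR_{\leq0}\ \forall j\}$. Rescaling identifies $Z^-$ with $Z$.

\begin{Lemma}\label{skeleton}
The inclusions $V^T\subset X^+\subset X\setminus Z^-$ are equivalences. If $A$ contains a pure power of each variable, then restriction to $Z$ gives an isomorphism $K^*(X,V^T)\cong K^*_c(Z)$. The same holds in orbifold cohomology.
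\end{Lemma}

\begin{proof}
Rescaling retracts $\{\re f^T>0\}$ onto $V^T$. Consider next the homotopy given by rescaling by $\tau\re w$, $\tau\geq0$. No $\re w_j$ decreases under it. The positive ones tend to $+\infty$ and the negative ones tend to $0$. So it preserves $X^+$ and $\{\re f^T>0\}$, and it moves every compact subset of the former into the latter. This proves the claim for the first inclusion. For the second, cover $X\setminus Z^-$ by the sets $\{w_j\notin\RR_{\leq0}\}$. In both covers, the intersection indexed by $J$ retracts onto $\{w_j=1\ \forall j\in J\}$.

Suppose that $A$ contains a pure power of each variable. For small $\lambda_0$ the polyhedron $\{r_i\geq0\ \forall i\}$ lies in $O$. By Lemma~\ref{faces}, $\Sigma$ is then its whole normal fan, with support $\RR^n_{\geq0}$. So the toric map $w\colon X\to\CC^n$ is proper.

Fix any $J$, possibly empty. In $\{w_j=1\ \forall j\in J\}$, rescale the other $w_j$ towards $0$. This preserves the compact fiber $W_J$ on which they vanish, and it moves every compact set into an arbitrarily small neighborhood of $W_J$. Since $W_J$ is a neighborhood deformation retract, $\{\re w_j>0\ \forall j\in J\}$ is equivalent to $W_J$. All these deformations preserve $Z$, so the intersection of this set with $Z$ is equivalent to $W_J$ too. Hence $(Z,Z\cap X^+)\subset(X,X^+)$ is an equivalence. Finally, $f^T\colon Z\to[0,\infty)$ is proper and is a product over $(0,\infty)$, and $Z\cap X^+=Z\cap\{f^T>0\}$. So $K^*(Z,Z\cap X^+)=K^*_c(Z)$.
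\end{proof}

\begin{Lemma}\label{duality}
Let $S\subset X$ be closed and semialgebraic. If $K^*_c(S)=0$, then $K^*(X,X\setminus S)=0$.
\end{Lemma}

\begin{proof}
The preimage $\widetilde S\subset U$ is the product of $S$ and the vector group $G^T_+$. So its one-point compactification $E$ has zero reduced $\Gu$-equivariant K-theory. By equivariant Alexander duality \cite[Section~III.4]{LMS}, the pair $(U,U\setminus\widetilde S)$ is stably the suspension by $\CC^m$ of the Spanier--Whitehead dual $E^\vee$. By the Thom isomorphism it suffices to show that $E^\vee$ has zero K-theory.

Induction from $\Gu$ to $\mathbb T=(S^1)^m$ preserves K-theory, and it commutes with duality up to a shift \cite[Section~II.6]{LMS}. So we may assume that $E$ is a finite $\mathbb T$-spectrum. Consider the class of finite $\mathbb T$-spectra $F$ with $K^*_{\mathbb T}(E\wedge F)=0$. It contains $S^0$ and is closed under shifts and cofibers. For a character $L$, it is closed under smash product with the sphere $S^L$, and hence with the unit circle $S(L)_+$. Every orbit of $\mathbb T$ is a product of such circles. So the class contains all finite spectra, and in particular $E^\vee$. But $K^*_{\mathbb T}(E^\vee)$ is a unital module over the ring $K^*_{\mathbb T}(E\wedge E^\vee)=0$.
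\end{proof}

\begin{Proposition}\label{rel}
If $\mu(A)<\infty$, there are isomorphisms
\[
K^*_c(Z)\cong K^*(X,V^T),\qquad H^*_{{\rm orb},c}(Z;\QQ)\cong H^*_{\rm orb}(X,V^T;\QQ).
\]
They commute with $\ch_\Gamma$ and with the actions of the $L_i$ and $D_i$, and they preserve the sectors.
\end{Proposition}

\begin{proof}
Let $\bar A$ be obtained by adding the monomials $x_1^d,\dots,x_n^d$, where $d>\mu(A)+1$ is a large multiple of $|G|$. We mark the corresponding objects with a bar. Replacing $c$ by a small perturbation of a high power $(c_i^r)$ does not change $\Sigma$. So we may assume that $\mu(f_c)=\mu(A)$ and that $c$ extends to a tropical vector for $\bar A$.

For $\sigma\in\Sigma$, the polyhedron of those $v$ for which the $z_i(e^{-v})$, $i\in\sigma$, are maximal contains a ray whose direction has positive entries. This direction can be chosen depending only on $A$ and $\sigma$. For large $d$ the new monomials are negligible along the ray. Thus $\Sigma\subset\bar\Sigma$, the orbifold $X$ is open in $\bar X$, and $Z=\bar Z[\Sigma]$.

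We claim that $(\bar\Y[\Sigma],\partial)\subset(\bar\Y,\partial)$ is a homology isomorphism on the fixed set of each subgroup of $G$. Let $\CC^J$ be the fixed subspace. By \eqref{piece}, the map $(v,\zeta)\mapsto((\min(r_i(v),R))_i,\zeta)$ from either $\bar\Y[\Sigma]$ or $\Y$ to $\bigcup_{\sigma\in\Sigma}[0,R]^\sigma\times Y_\sigma$ is an isomorphism on the relative homology of fixed sets. By Proposition~\ref{model}, our two pairs therefore have the homology of the Milnor pairs of $f|_{\CC^J}$ and $\bar f|_{\CC^J}$.

The Milnor ring of $f|_{\CC^J}$ is a quotient of that of $f$. By finite determinacy, the two restrictions have the same finite Milnor number. So both homologies are free, of equal rank, and concentrated in degree $|J|$. The quotient of one pair by the other is built from the fixed sets of the pieces \eqref{piece}. These have homotopy dimension at most $|J|$. Hence the homology of the quotient vanishes above degree $|J|$ and is torsion free in degree $|J|$. The long exact sequence now proves the claim.

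It follows that the inclusion is an isomorphism in $G$-equivariant K-homology. By Proposition~\ref{tdual}, $K^*_c(Z)\to K^*_c(\bar Z)$ is an isomorphism, so $K^*_c(\bar Z^-\setminus Z^-)=0$. By Lemma~\ref{duality} and excision, the restriction $K^*(\bar X,\bar X\setminus\bar Z^-)\to K^*(X,X\setminus Z^-)$ is an isomorphism. With Lemma~\ref{skeleton} we obtain
\[
K^*_c(Z)\xrightarrow{\ \cong\ }K^*_c(\bar Z)\xleftarrow{\ \cong\ }K^*(\bar X,\bar V^T)\xrightarrow{\ \cong\ }K^*(X,V^T).
\]
The same arrows exist in rational orbifold cohomology, and the Chern character shows that they are isomorphisms. The compatibilities follow from naturality.
\end{proof}

This completes the proof of Theorem~\ref{t2}.

\subsection{Proofs of Theorem \ref{t1} and Corollary \ref{c1}}\label{s:end}

Let $G=1$ and $\mathcal C=\{c\mid\mu(f_c)=\mu(A)\}$. For $c\in\mathcal C$, the space $B/V_\lambda$ is homotopy equivalent to a bouquet of $n$-spheres \cite{Mi}. So the Chern character identifies $K_n(B,V_\lambda)$ with $H_n(B,V_\lambda;\ZZ)$, and $K_{n+1}(B,V_\lambda)=0$. The set $\mathcal C$ contains tropical vectors with triangulation $\Sigma$. For these, Theorem~\ref{t2} and Proposition~\ref{rel} give everything in Theorem~\ref{t1} except the statement on monodromy.

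Over the connected set $\mathcal C$ the Milnor lattices form a local system. Indeed, for $c$ near $c_0$, the Milnor fiber of $f_c$ has the same homology as the fiber of $f_c$ in a Milnor ball of $f_{c_0}$ \cite{LR}. It follows that the periods are holomorphic in $(c,\log\lambda)$. Trivialize the local system near a tropical vector. There are only countably many possible isomorphisms $\Phi$. So one of them satisfies the period formula on a set of real vectors $c$ of positive measure. It then satisfies the formula for all nearby complex $c$, and hence along every path in $\mathcal C$.

Continuation around $\lambda=0$ multiplies the $\ell$-th term of \eqref{I} by $e^{2\pi\ii(\ell_++D_+)}$. By \eqref{chG}, tensoring $\Phi(\gamma)$ with $L_1\cdots L_m$ has the same effect. The forms $\omega_k/df$ span the cohomology of the Milnor fiber \cite[Section~12]{AGV}, so the periods determine $\gamma$. This proves Theorem~\ref{t1}.

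In the weighted homogeneous case $\ell_+=\deg x^k$ for $\ell\in\LL_k$. The relations $\sum_ia_{ij}D_i=0$ give $D_+=0$. Comparing \eqref{psi}, \eqref{I} and \eqref{mir}, we get
\[
\Psi=\mir^{-1}\circ\ch_\Gamma\circ\,\Phi .
\]
Since $\Psi$, $\ch_\Gamma$ and $\Phi$ are isomorphisms over $\CC$, so is the map defined by \eqref{mir}. The statement on lattices follows.

Finally, let $f$ be invertible with all $c_i=1$. Then $c$ is tropical and $\LL_k=\{kA^{-1}\}$. So \eqref{mir} has a single term, and this term is defined over $\QQ$. It involves only the sector of $e^{-2\pi\ii kA^{-1}}$. This sector determines, and is determined by, the character by which the diagonal symmetries of $f$ act on $\omega_k$. The residue pairing pairs inverse characters, so $\mir(x^{k-\mathbf 1})$ lies in the sector of $e^{2\pi\ii kA^{-1}}$. This proves Corollary~\ref{c1}. \qed

\end{document}
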